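\documentclass{amsart}

\usepackage{amssymb,amsmath,amsfonts,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{cor}{Corollary}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{definition}{Definition}

\DeclareMathOperator{\tor}{Tor}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Kos}{Kos}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\newcommand{\ft}{\mathfrak t}
\newcommand{\x}{\mathbf x}
\newcommand{\eps}{\varepsilon}
\newcommand{\ehk}{e_{\mathrm{HK}}}
\newcommand{\fn}{{}^{f^n}\!\!}

\begin{document}
\title[A SHARP GAP FOR SINGULAR LOCAL RINGS]
{A SHARP GAP BETWEEN REGULAR AND SINGULAR\\ LOCAL RINGS IN POSITIVE
CHARACTERISTICS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
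We find the smallest values that the Hilbert-Kunz multiplicity, its
higher $\tor$ counterparts $\ft_i$, and their alternating sums take on
unmixed singular local rings of given dimension and characteristic.
All these minima are attained at the ordinary double point, and in
dimension at least two they are attained nowhere else. This turns the
regularity criteria of Li and of Aberbach and Li into optimal
inequalities, and it proves the conjecture of Watanabe and Yoshida.
As an application, we obtain the sharp upper bound for the
$F$-signature of a singular local ring.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(R,\m,k)$ is a Noetherian local ring of characteristic
$p>0$, dimension $d$ and Hilbert-Samuel multiplicity $e(R)$, and
$q=p^n$ with $n\geq1$. We write $\fn R$ for $R$ regarded as a module
through the $n$-th power of Frobenius, $F^n$ for base change along
that map, and $\ell$ for length. We call $R$ \emph{unmixed} if all
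associated primes of its completion have dimension $d$. An unmixed
ring that is not regular has $e(R)\geq 2$ \cite[40.6]{N}.

Let $G$ be the minimal free resolution of $k$, so that
$H_i(F^n(G))=\tor_i(k,\fn R)$. The limits
\[\ft_i(R)=\lim_{n\to\infty}\ell(H_i(F^n(G)))/q^d\]
exist by \cite{Se}, and $\ft_0(R)$ is the Hilbert-Kunz multiplicity
$\ehk(R)$ of \cite{Mo}. Watanabe and Yoshida \cite{W-Y1} showed that
$\ehk(R)>1$ if $R$ is unmixed and not regular. For the next two
invariants, Li proved the following.

\begin{thm}[\cite{Li}]\label{li}
One has $0\leq \ft_1(R)-\ehk(R)+1\leq\ft_2(R)$. Each of the conditions
$\ft_1(R)=0$, $\ft_2(R)=0$ and $\ehk(R)-1=\ft_1(R)$ is equivalent to the
regularity of $R$.
\end{thm}

Aberbach and Li \cite{A-Li} then showed that the vanishing of any one
$\ft_i(R)$ with $i>0$ forces regularity. The $\ft_i$ and their alternating
sums have since been studied under the names Frobenius Betti numbers
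and Frobenius Euler characteristics \cite{DHN,DPY}. Our aim is to
determine exactly how close a singular ring can come to satisfying
these criteria.

\begin{definition}
For a complex $C$ in degrees $\geq0$ with homology of finite length, put
$\chi_i(C)=\sum_{j=0}^i(-1)^{i-j}\ell(H_j(C))$. For $i\geq0$ define
\[\rho_i(R,q)=\chi_i(F^n(G))-(-1)^iq^d,\qquad
\rho_i(R)=\lim_{n\to\infty}\rho_i(R,q)/q^d.\]
\end{definition}

Thus $\rho_0=\ehk-1$, and $\ft_i=\rho_{i-1}+\rho_i$ for $i\geq1$. All the
$\rho_i$ vanish on regular rings, and the inequalities of
Theorem~\ref{li} say that $\rho_1\geq0$ and $\rho_2\geq0$.

A quadratic form is \emph{nondegenerate} if it has no nontrivial zero
in common with its partial derivatives over an algebraic closure.
Over an algebraically closed field, such a form in $d+1$ variables
is equivalent to
\[g_d=\begin{cases}
X_0X_1+\cdots+X_{d-1}X_d & \text{if $d$ is odd},\\
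X_0X_1+\cdots+X_{d-2}X_{d-1}+X_d^2 & \text{if $d$ is even}.
\end{cases}\]
We call $R$ an \emph{ordinary double point} if its associated graded
ring is $k[X_0,\dots,X_d]$ modulo a nondegenerate quadratic form. Put
\[Q_d=\mathbb F_p[[X_0,\dots,X_d]]/(g_d),\qquad w_d(q)=\rho_0(Q_d,q),
\qquad \eps_d=\ehk(Q_d)-1>0.\]
For example, $\eps_1=1$, $\eps_2=1/2$ and $\eps_3=1/3$; in higher
dimensions $\eps_d$ depends on $p$. We prove the following.

\medskip

\noindent\textbf{Main Theorem} (Theorems~\ref{main} and~\ref{equal}).
Let $R$ be a local ring of dimension $d$ and characteristic $p>0$ which
is not regular. Then
\begin{enumerate}
\item[(a)] $\rho_i(R)\geq\eps_d$ for all $i\geq1$, and also for $i=0$ if
$e(R)\geq2$;
\item[(b)] $\ft_i(R)\geq2\eps_d$ for all $i\geq1$, unless $i=d=e(R)=1$.
\end{enumerate}
If $R$ is unmixed and $d\geq2$, these four conditions are equivalent:
\begin{enumerate}
\item[(i)] $R$ is an ordinary double point,
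\item[(ii)] $\rho_i(R)=\eps_d$ for all $i\geq0$,
\item[(iii)] $\ft_i(R)=2\eps_d$ for some $i\geq1$,
\item[(iv)] $\rho_i(R)=\eps_d$ for some $i\geq0$.
\end{enumerate}

\medskip

For $i=0$ this says that $Q_d$ has the smallest Hilbert-Kunz
multiplicity among unmixed singular rings, and it identifies the
rings attaining this value. Both statements were conjectured by
Watanabe and Yoshida \cite[Conjecture 4.2]{W-Y2}. The inequality was
known for $d\leq7$ and for $e(R)\leq5$ \cite{W-Y2,A-E,CS-A}, for complete
intersections \cite{E-S,C}, and for licci and generic determinantal
rings \cite{C-M}. The equality case for complete intersections is due
to Castillo-Rey \cite{C}. For arbitrary unmixed singular rings, the
known estimate was $\ehk(R)\geq1+1/(d!\,d^d)$ \cite{CDHZ}. The remaining
part of the conjecture concerns $Q_d$ alone and was already settled: for
odd $p$, the number $\eps_d$ is at least the coefficient of $x^d$ in
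$\sec x+\tan x$, which is asymptotic to $2(2/\pi)^{d+1}$; see
\cite{Tr,Ka,Me}.

The idea of the proof is to take two arcs through the singular point
and to show that their Frobenius neighborhoods have small
intersection. The intersection is controlled by the Jordan blocks of
a tangent hyperplane along each arc. The use of Jordan blocks for
Hilbert-Kunz functions goes back to Han and Monsky \cite{H-M}, and the
semicontinuity argument that we use for hypersurfaces is that of
Enescu and Shimomoto \cite{E-S}.

Section 2 proves the inequalities and Section 3 treats equality. In
Section 4, the same method gives the bound on the $F$-signature
conjectured in \cite{JNSWY}.

\section{The Main Result}

Completing $R$, and then taking the completed base change from a
coefficient field to its algebraic closure, changes neither the
numbers $\rho_i(R,q)$ and $e(R)$ nor the hypotheses and conclusions of
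the Main Theorem. In all proofs we therefore assume that \emph{$R$ is
complete and $k\subset R$ is algebraically closed}. Then $\fn R$ is a
finite $R$-module with Betti numbers $\ell(H_j(F^n(G)))$.

We need Seibert's estimate \cite[Proposition 1]{Se}. If $P$ is a complex
of finite free modules in degrees $\geq0$, and $M$ is a finite module
such that $P\otimes M$ has homology of finite length, then
\begin{equation}\label{seibert}
\ell(H_j(F^n(P)\otimes M))=O(q^{\dim M}).
\end{equation}

Let $Y$ be an operator with $Y^q=0$ on a finite-dimensional vector space
over a field $K$. If its Jordan blocks have sizes
$\lambda_1,\lambda_2,\dots$, we call $\sum_a\lambda_a(q-\lambda_a)$ its
\emph{weight}. Passing to a syzygy over $K[Y]/(Y^q)$ replaces each
$\lambda_a$ by $q-\lambda_a$ and possibly adds blocks of size $q$, so it
preserves the weight. For a nonunit $h\in K[[x_1,\dots,x_{d-1}]]$, let
$w(h,q)$ be the weight of multiplication by $h$ on
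$K[[x_1,\dots,x_{d-1}]]/(x_1^q,\dots,x_{d-1}^q)$.

Our first lemma collects known facts about hypersurfaces; compare
\cite{E-S,H-M,DHN}.

\begin{lem}\label{hyp}
Let $K$ be a field of characteristic $p$, let $d\geq1$, and let $\n$ be
the maximal ideal of $S=K[[X_0,\dots,X_d]]$. Let $0\neq g\in\n^2$.
\begin{enumerate}
\item[(a)] $\rho_0(S/(g),q)\geq w_d(q)$, with equality if the quadratic
part of $g$ is nondegenerate.
\item[(b)] If $g=X_0X_1-h(X_2,\dots,X_d)$, then $\rho_0(S/(g),q)=w(h,q)$.
\item[(c)] If $g\notin\n^3$, then $\rho_i(S/(g),q)$ is independent of $i$.
\end{enumerate}
\end{lem}

\begin{proof}
We may enlarge $K$, so let it be algebraically closed.

(a) We use the splitting lemma, which holds in every characteristic. If
the quadratic part of a series is $X_0X_1$ plus a form in the other
variables, then successive substitutions in $X_0,X_1$ turn the series into
$X_0X_1$ plus a series in the other variables. Hence a series with
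nondegenerate quadratic part becomes $g_d$, except that for even $d$ the
term $X_d^2$ may carry a unit. Dividing by this unit and rescaling
$X_0,X_2,\dots,X_{d-2}$ removes it. This proves the equality.

For arbitrary $g$, the series $g+tg_d$ has nondegenerate quadratic part
over $K(t)$. The corank of multiplication by it modulo $\n^{[q]}$ can
only increase when we set $t=0$. This proves the inequality.

(b) A Jordan block of $h$ of size $\lambda$ contributes the summand
\[K[X_0,X_1]/(X_0^q,X_1^q,(X_0X_1)^\lambda)\]
to $S/(g,\n^{[q]})$. This summand has length $q\lambda+\lambda(q-\lambda)$,
and the sizes add up to $q^{d-1}$.

(c) Modulo a minimal reduction, $S/(g)$ becomes $\Lambda=K[u]/(u^2)$. The
maximal Cohen-Macaulay module $\fn\,(S/(g))$ becomes $\Lambda^a\oplus K^b$
with $2a+b=2q^d$. Its Betti numbers are $a+b,b,b,\dots$, so
$\rho_i(S/(g),q)=b/2$ for all $i$.
\end{proof}

Part (b) gives $w_d(q)\leq q^d$, which is also clear for $d=0$. Part (a)
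with $g=g_{d-1}$ gives $\eps_d\leq\eps_{d-1}$.

The next lemma is the intersection estimate on which the proof rests.

\begin{lem}\label{common}
Let $C$ and $C'$ be $k[[Y,Z]]$-modules. Suppose that $C$ is finite free
over $k[[Z]]$ and that $Y$ is nilpotent on it, with Jordan blocks
$\lambda_1\geq\lambda_2\geq\cdots$ over $k((Z))$. Suppose that $C'$ is finite
free over $k[[Y]]$ and that $Z$ is nilpotent on it, with Jordan blocks
$\mu_1\geq\mu_2\geq\cdots$ over $k((Y))$. Extend both sequences by zeros.
If $D$ is a quotient of both $C$ and $C'$, then
\[\ell(D)\leq\sum_a\lambda_a\mu_a\leq
\frac12\Big(\sum_a\lambda_a^2+\sum_a\mu_a^2\Big).\]
\end{lem}

\begin{proof}
Let $C'_j$ be the kernel of $Z^j$ on $C'$, and let $D_j$ be its image in
$D$. The module $C'_j/C'_{j-1}$ is killed by $Z$ and embeds in $C'$ via
$Z^{j-1}$. So it is free over $k[[Y]]$, of rank $b=\#\{a:\mu_a\geq j\}$.
Hence $M=D_j/D_{j-1}$ is killed by $Z$ and is generated by $b$ elements
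over $k[[Y]]$. In particular, $\ell(M/Y^tM)\leq bt$ for all $t\geq0$.

Let $L$ be the preimage of $D_j$ in $C$. Then $Y^tM$ is a quotient of
$Y^tL/ZY^tL$, whose length is
$\rank_{k[[Z]]}Y^tL\leq\sum_a\max(\lambda_a-t,0)$. Taking
$t=\lambda_{b+1}$ and adding the two bounds, we get
$\ell(M)\leq\lambda_1+\cdots+\lambda_b$. When we sum over $j$, each
$\lambda_a$ occurs $\mu_a$ times.
\end{proof}

We now construct the arcs. They are the branches lying over a
general line in a general Noether normalization.

\begin{lem}\label{arcs}
Suppose that $d\geq1$ and that $R_\fP$ is a field whenever
$\dim R/\fP=d$. Put $e=e(R)$. There are a minimal reduction
$(\x,z)=(x_1,\dots,x_{d-1},z)$ of $\m$ and an element $c$ of
$A=k[[\x,z]]$ with the following properties.
\begin{enumerate}
\item[(a)] $R_c$ is \'etale of degree $e$ over $A_c$, and $c\notin(\x)$.
If $d\geq2$, then also $c\notin(z)$.
\item[(b)] Map $A$ to $k((z))$ by $\x\mapsto0$. Let $K$ be any finite
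extension of $k((z))$ that splits the \'etale algebra
$R\otimes_Ak((z))$, let $V$ be its valuation ring, and let
$\phi_1,\dots,\phi_e\colon R_c\to K$ be the resulting distinct
homomorphisms. Then
\[\phi_j(\m)\subset zV,\qquad \phi_j(\partial r/\partial x_a)\in V
\quad\text{for all $r\in R$ and all $a$, $j$.}\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\dim R/\fP=d$, and let $L=R_\fP$. Since $k$ is perfect, the module
$\Omega$ of continuous differentials of $R/\fP$ over $k$ has rank $d$
\cite[\S30]{Mat}. Let $\mathcal O\subset L$ be one of the finitely many
Rees valuation rings of $\m/\fP$ \cite[Chapter 10]{S-H}. The
differentials of a fixed set of generators of $\m$ span a free
$\mathcal O$-module of rank $d$ in $\Omega\otimes L$, and this module
contains $dr$ for every $r\in R$.

Let $x_1,\dots,x_d$ be general $k$-linear combinations of the generators.
They generate a reduction of $\m$, and their differentials form a basis
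of each of these finitely many free modules. Put
$A=k[[x_1,\dots,x_d]]$. Then $R\otimes_A\operatorname{Frac}A=\prod R_\fP$
is \'etale of degree $e$ over $\operatorname{Frac}A$, and
$\partial r/\partial x_a$ lies in every $\mathcal O$.

Every extension to $L$ of the order valuation of $A$ is a Rees
valuation. Indeed, it comes from a height one prime containing $x_1$ in
the integral closure of $A[x_2/x_1,\dots,x_d/x_1]$ in $L$, and this ring
is the normalization of $(R/\fP)[\m/x_1]$. Therefore each
$\partial r/\partial x_a$ is integral over the ring of the order
valuation.

Let $r$ run through finitely many $A$-module generators of $R$, and fix
such integral equations. Choose $0\neq c\in A$ such that $R_c$ is \'etale
over $A_c$ and all coefficients of the equations have the form $b/c$ with
$b\in A$. Necessarily $\ord b\geq\ord c$. Choose $\alpha\in k^d\setminus0$
at which the leading form of $c$ is nonzero. The substitution
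$x_a\mapsto\alpha_az$ sends $c$ to a series of order $\ord c$, so it sends
each $b/c$ into $k[[z]]$. Hence its extensions $\phi_j$ send
$\partial r/\partial x_a$ into $V$, first for the generators and then, by
the Leibniz rule, for all $r\in R$. Since $\m$ is integral over
$(x_1,\dots,x_d)$, we also have $\phi_j(\m)\subset zV$.

These properties survive a $k$-linear change of the $x_a$, so we may
assume that $\alpha=(0,\dots,0,1)$ and put $z=x_d$. If $d\geq2$, adding to
$z$ a general linear combination of $x_1,\dots,x_{d-1}$ ensures that
$z$ does not divide $c$.
\end{proof}

We fix some notation in the situation of Lemma~\ref{arcs}. Write
$V=k[[\tau]]$, let $v$ be its valuation, and put
\[m=v(z),\qquad R'=R\otimes_{k[[z]]}V.\]
The ring $R'$ is complete local and is free of rank $m$ over $R$. Extend
$\phi_j$ to a $V$-algebra map $R'\to V$, with kernel $\p_j$. By
Lemma~\ref{arcs}(b) we have $\m R'\subset(\p_j,z)$. Both ideals have
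colength $m$, so
\begin{equation}\label{max}
\m R'=(\p_j,\tau^m).
\end{equation}
Since $R'_c$ is \'etale over $V[[\x]]_c$, the ring $R'_{\p_j}$ is regular,
with completion $K[[\x]]$. For $u\in R'$ define the \emph{tangent
hyperplanes}
\[y_j=u-\phi_j(u)-\sum_{a=1}^{d-1}\phi_j(\partial u/\partial x_a)\,x_a
\qquad(1\leq j\leq e).\]
The coefficients lie in $V$, so $y_j\in\p_j\subset R'$. The image $h_j$ of
$y_j$ in $K[[\x]]$ lies in $(\x)^2$. By Lemma~\ref{hyp}, and because every
$\phi_l$ kills $\x$, we have
\begin{equation}\label{tangent}
w(h_j,q)\geq w_d(q),\qquad \phi_l(y_j)=\phi_l(u)-\phi_j(u).
\end{equation}

Fix $i\geq0$, and let $P$ be the minimal free resolution of $R'/\p_1$ over
$R'$. The modules $H_j(F^n(P))$ are finite over $V$. Frobenius is flat on
$R'_{\p_1}$, so they are torsion for $j>0$, while $H_0$ has rank $q^{d-1}$.
Let $M_q$ be the torsion submodule of $H_i(F^n(P))$, and put
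\[\psi_q(a)=\ell(M_q/\tau^aM_q)\qquad(a=0,1,2,\dots).\]
This function is concave and vanishes at $0$. Writing $\Kos$ for the
Koszul complex, we get from the long exact homology sequence
\begin{equation}\label{psi}
\psi_q(a)=\chi_i\big(F^n(P)\otimes\Kos(\tau^a)\big)-(-1)^iaq^{d-1}.
\end{equation}
For $s\geq1$, the complex $P\otimes\Kos(\tau^s)$ resolves
$R'/(\p_1,\tau^s)$. For $s=m$ so does $G\otimes_RR'$, by \eqref{max}. Hence
\begin{equation}\label{rho}
\psi_q(mq)=m\,\rho_i(R,q).
\end{equation}

\begin{prop}\label{key}
Suppose that $e\geq2$. Choose $u\in R'$ for which
$\delta=v(\phi_1(u)-\phi_2(u))$ is as small as possible. Then
$m\leq\delta<\infty$, and
\[\rho_i(R,q)\geq\frac{\psi_q(\delta q)}{\delta}
\geq\frac{w(h_1,q)+w(h_2,q)}2\geq w_d(q).\]
\end{prop}

\begin{proof}
The maps $\phi_1$ and $\phi_2$ are distinct and agree modulo $z$, so
$m\leq\delta<\infty$. The first inequality follows from \eqref{rho} and
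concavity, and the last from \eqref{tangent}. We prove the middle one.

Consider the complete local ring
\[\widetilde R=R'[Y_1,\dots,Y_e]/(Y_1^q-y_1,\dots,Y_e^q-y_e),\]
which is free over $R'$. Make $\fn R'$ an $\widetilde R$-module by letting
$Y_j$ act as ordinary multiplication by $y_j$. Take a resolution of it by
finite free $\widetilde R$-modules, and let $N$ be the $i$-th syzygy; for
$i=0$ this means $N=\fn R'$. The resolution is also free over $R'$, say with
ranks $b_0,b_1,\dots$. Since $\fn R'$ is free of rank $q^d$ at each $\p_j$,
the module $N$ is free there of rank
\[r=b_{i-1}-b_{i-2}+\cdots+(-1)^{i-1}b_0+(-1)^iq^d.\]
The complex $0\to N\to R'^{\,b_{i-1}}\to\cdots\to R'^{\,b_0}\to0$ computes
$\tor_j^{R'}(-,\fn R')$ for $j\leq i$. Tensor it with $R'/(\p_1,\tau^s)$ and
take the Euler characteristic. By \eqref{psi}, this gives
\begin{equation}\label{syz}
\ell(N/(\p_1,\tau^s)N)=sr+\psi_q(sq)\qquad(s\geq1).
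\end{equation}

Next we compute the weight of $Y_j$ on $N_j=N\otimes_{R'}\kappa(\p_j)$, where
$\kappa(\p_j)=K$. The fiber $\fn R'\otimes\kappa(\p_j)$ is
$K[[\x]]/(\x)^{[q]}$ with scalars restricted to $K^q$. As $[K:K^q]=q$, the
operator $Y_j$ has weight $q\,w(h_j,q)$ on it. The resolution splits over
$R'_{\p_j}$, so it remains exact after tensoring with $\kappa(\p_j)$, and its
terms then become free over $K[Y_j]/(Y_j^q)$. Thus $Y_j$ also has weight
$q\,w(h_j,q)$ on $N_j$. Equivalently, its Jordan blocks on $N_j$ satisfy
\begin{equation}\label{squares}
\sum_a\lambda_a^2=q\,\big(r-w(h_j,q)\big).
\end{equation}

Let $C_j$ be the image of $N$ in $N_j$. It is an $\widetilde R$-module, free
of rank $r$ over $V$. Let $D$ be the cokernel of $N\to C_1\oplus C_2$. It is
isomorphic to $N$ modulo the sum of the kernels of the two maps
$N\to C_j$, so it is a common quotient of $C_1$ and $C_2$.

By \eqref{tangent}, $Y_2^q$ acts on $C_1$ as an element of $V$ of valuation
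$\delta$. Therefore each $Y_1^aC_1$, $a\geq0$, is finite free over
$k[[Y_2]]$, and
\[\rank_{k[[Y_2]]}Y_1^aC_1=\frac{\delta}{q}\,\rank_VY_1^aC_1.\]
So passing from $K$ to $k((Y_2))$ multiplies the number of Jordan blocks of
$Y_1$ of each size by $\delta/q$. By \eqref{squares}, the sum of the squares
of the sizes becomes $\delta(r-w(h_1,q))$. The same holds with the indices
interchanged. Lemma~\ref{common}, applied over $k[[Y_1,Y_2]]$, gives
\begin{equation}\label{D}
\ell(D)\leq\delta\Big(r-\frac{w(h_1,q)+w(h_2,q)}2\Big)
\leq\delta\,(r-w_d(q)).
\end{equation}

Finally, put $I=\p_1+\p_2$. By the choice of $\delta$, we have
$I=(\p_1,\tau^\delta)=(\p_2,\tau^\delta)$. The cokernel of
\[N/IN\to C_1/\tau^\delta C_1\oplus C_2/\tau^\delta C_2\]
is a quotient of $D$, so $\ell(N/IN)\geq2\delta r-\ell(D)$. Together with
\eqref{syz} and \eqref{D}, this is the middle inequality.
\end{proof}

We can now prove the inequalities of the Main Theorem. When
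$e(R)\geq2$, they hold even before passing to the limit.

\begin{thm}\label{main}
Let $R$ be a local ring of dimension $d$ and characteristic $p>0$ which
is not regular.
\begin{enumerate}
\item[(a)] If $e(R)\geq2$, then $\rho_i(R,q)\geq w_d(q)$ for all $i\geq0$
and all $q$.
\item[(b)] If $e(R)=1$, then $\rho_0(R)=0$ and $\rho_i(R)\geq1$ for all
$i\geq1$.
\end{enumerate}
In particular, parts {\rm(a)} and {\rm(b)} of the Main Theorem hold.
\end{thm}

\begin{proof}
(a) By Proposition~\ref{key}, we may assume that $B=R_\fP$ is not a field
for some $\fP$ with $\dim R/\fP=d$; this includes the case $d=0$. The
residue field $\kappa$ of the Artinian ring $B$ has $[\kappa:\kappa^q]=q^d$.
So in a free resolution of $\fn B$ with ranks $b_j$, the $(i+1)$-th
syzygy has length
\[\ell(B)\big(b_i-b_{i-1}+\cdots+(-1)^ib_0-(-1)^iq^d\big).\]
For the localization of the minimal resolution of $\fn R$, this number is
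$\ell(B)\rho_i(R,q)$. It is smallest for the minimal resolution over $B$,
where it equals $\ell(B)q^d\rho_i(B,q)$. By Kunz's theorem \cite{K}, $\fn B$
is not free, so it has infinite projective dimension. Thus the integer
$\rho_i(B,q)$ is positive, and $\rho_i(R,q)\geq q^d\geq w_d(q)$.

(b) There is a unique prime $\fP$ with $\dim R/\fP=d$. Moreover, $R_\fP$ is
a field and $R/\fP$ is regular. The module $\fP$ has dimension less than
$d$, and $\fn\,(R/\fP)\cong(R/\fP)^{q^d}$. By \eqref{seibert}, $\ft_i(R)$ is
therefore the $i$-th Betti number of $R/\fP$ over $R$. In particular
$\rho_0(R)=0$.

Factoring out an element of $\m$ that is regular on a module multiplies
its Poincar\'e series by $1+T$. Hence the Poincar\'e series $\Pi(T)$ of $k$
is $(1+T)^d\sum\ft_i(R)T^i$, and
\[\sum_{i\geq0}\big(\rho_i(R)+(-1)^i\big)T^i=\Pi(T)/(1+T)^{d+1}.\]
Let $\nu$ be the embedding dimension of $R$, and $b$ the number of relations
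in a minimal Cohen presentation. The product formula \cite[\S7.1]{Av} shows
that $\Pi(T)$ is $(1+T)^\nu(1-T^2)^{-b}$ times a series with nonnegative
coefficients and constant term $1$. Here $\nu\geq d+1$. Also $b\geq2$,
because a singular hypersurface has multiplicity at least $2$. So the
displayed series dominates $(1-T^2)^{-2}=1+2T^2+3T^4+\cdots$
coefficientwise, which proves (b).

The last assertion follows from $\eps_d\leq1$ and
$\ft_i=\rho_{i-1}+\rho_i$. When $e(R)=i=1$ and $d\geq2$, use also
$2\eps_d\leq2\eps_2=1$.
\end{proof}

The case $i=0$ is a statement about the whole Hilbert-Kunz function.

\begin{cor}
If $R$ is unmixed and not regular, then for every $q$
\[\ell(R/\m^{[q]})\geq\ell\big(Q_d/(X_0^q,\dots,X_d^q)\big).\]
\end{cor}

\begin{remark}
The restrictions in the Main Theorem are needed. For $d\geq1$, the ring
$k[[x_1,\dots,x_d,y]]/(x_1y,\dots,x_dy,y^2)$ has $\ehk=\ft_1=1$, by the proof
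above. So (a) fails for it when $i=0$, and (b) fails when $i=d=1$. When
$d=2$ it satisfies (iii) without being an ordinary double point. In
dimension one, every hypersurface of multiplicity two satisfies (ii).
\end{remark}

\section{The Case of Equality}

We start with hypersurfaces. The following lemma is due to
Castillo-Rey \cite{C}; for its last assertion see also \cite{PSSY}. We
include a short proof that works in all characteristics.

\begin{lem}\label{strict}
In the notation of Lemma~\ref{hyp}, suppose that $d\geq2$ and that the
quadratic part of $g$ is degenerate. Then $\rho_0(S/(g))>\eps_d$. In
particular, $\eps_{d-1}>\eps_d$.
\end{lem}

\begin{proof}
Extend $K$ and choose coordinates in which the quadratic part of $g$ does
not involve $X_d$. As in Lemma~\ref{hyp}(a), we may replace $g$ by
$g+tg_{d-1}$ and apply the splitting lemma. Put $b=\lfloor d/2\rfloor$. We
are reduced to comparing $g=g_{2b-1}+h$ with $g_d=g_{2b-1}+h_0$, where $h$
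and $h_0$ involve only the remaining one or two variables:
\begin{align*}
h&\in z^3K[[z]], & h_0&=z^2 &&\text{if $d$ is even},\\
h&\in y^2+(y,z)^3, & h_0&=yz &&\text{if $d$ is odd}.
\end{align*}
Let $B$ be $K[z]/(z^q)$ or $K[y,z]/(y^q,z^q)$, respectively. Then
$\ell(S/(g,\n^{[q]}))=\sum\ell(B/(h^\lambda))$, where $\lambda$ runs over the
Jordan blocks of $g_{2b-1}$ on
$K[X_0,\dots,X_{2b-1}]/(X_0^q,\dots,X_{2b-1}^q)$. The same formula holds for
$g_d$ and $h_0$. Specializing $h+th_0$ to $h$ shows that
\[\gamma(\lambda):=\ell(B/(h^\lambda))-\ell(B/(h_0^\lambda))\geq0.\]

Call a block \emph{small} if $\lambda\leq q/6$. The operator $X_0X_1$ on
$K[X_0,X_1]/(X_0^q,X_1^q)$ has two blocks of each size less than $q$. Take
the sum of those of size at most $q/(6b)$, and form its $b$-fold tensor
product. For large $q$, this is a direct summand for $g_{2b-1}$ having only
small blocks. Hence the sizes of the small blocks add up to at least
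$\eta q^{2b}$, for some constant $\eta>0$.

If $d$ is even, then $\gamma(\lambda)\geq\lambda$ for small blocks, and
we are done. Let $d$ be odd. By Weierstrass preparation we may assume that
$h=y^2+a(z)y+a'(z)$, with $\ord a\geq2$ and $\ord a'\geq3$. Give $y$ degree
$3$ and $z$ degree $2$. The remainder of $y^q$ on division by $h^\lambda$
involves only monomials $y^jz^l$ with $j<2\lambda$ and $3j+2l\geq3q$. For a
small block this forces $l\geq q$. So $\ell(B/(h^\lambda))=2\lambda q$, and
$\gamma(\lambda)=\lambda^2$. The total number of blocks is the Hilbert-Kunz
function of $Q_{2b-1}$, which is $O(q^{2b-1})$. By the Cauchy-Schwarz
inequality, $\sum\gamma(\lambda)$ is at least a positive constant times
$q^{2b+1}=q^d$.

For the last assertion, take $g=g_{d-1}$.
\end{proof}

We return to the notation of Section 2. The next lemma says that the
concavity used in Proposition~\ref{key} is strict for an extremal ring.
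Its proof adapts Monsky's convergence argument \cite{Mo}. For $i=0$,
limits of functions like $\psi_q$ are studied in \cite{M-M}.

\begin{lem}\label{concave}
Suppose that $R$ is reduced and unmixed, $d\geq2$, $e\geq2$, and
$\rho_i(R)=\eps_d$. Then for every integer $s>m$,
\[\limsup_{q\to\infty}\psi_q(sq)/q^d<s\,\eps_d.\]
\end{lem}

\begin{proof}
The ring $R'$ is torsion-free over $A'=V[[\x]]$, and it is \'etale over
$A'$ after inverting $c$. So the natural map
${}^f\!A'\otimes_{A'}R'\to{}^f\!R'$ gives an exact sequence
\[0\to R'^{\,p^d}\to{}^f\!R'\to T\to0,\]
where $T$ is killed by a power of $c$. Since $\tau$ does not divide $c$,
the modules $T/\tau T$ and $(0:_T\tau)$ have dimension at most $d-2$.
Tensor the sequence with $F^n(P)\otimes\Kos(\tau^a)$. By \eqref{psi} and
\eqref{seibert},
\begin{align*}
|\psi_{pq}(pa)-p^d\psi_q(a)|
&\leq\sum_{j\leq i+1}\ell\big(H_j(F^n(P)\otimes\Kos(\tau^a)\otimes T)\big)\\
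&\leq a\sum_{j\leq i+1}\ell\big(H_j(F^n(P)\otimes\Kos(\tau)\otimes T)\big)
\leq Caq^{d-2},
\end{align*}
with $C$ independent of $a$ and $q$. Divide by $p^daq^{d-1}$ and iterate.
For powers $q\geq q_0$ of $p$ we obtain
\[\frac{\psi_q(q/q_0)}{(q/q_0)\,q^{d-1}}\geq
\frac{\psi_{q_0}(1)}{q_0^{d-1}}-\frac{C}{q_0}.\]

The element $\tau$ is regular on $R'$, and $P/\tau P$ resolves $k$ over
$R'/\tau R'=R/zR$. This ring has dimension $d-1$ and multiplicity
$e\geq2$. By \eqref{psi} and Theorem~\ref{main},
\[\psi_{q_0}(1)=\rho_i(R/zR,q_0)\geq w_{d-1}(q_0).\]
Since $\eps_{d-1}>\eps_d$, we can fix $q_0>1$ and $\eta>0$ such that, for all
$q\geq q_0$, the concave function
\[a\mapsto q^{-d}\big(\psi_q(a)-\eps_d\,a\,q^{d-1}\big)\]
is at least $\eta$ at $a=q/q_0$. By \eqref{rho}, its value at $a=mq$ tends
to $0$. So its value at $a=sq$ has upper limit at most
$-\eta(s-m)/m<0$.
\end{proof}

\begin{thm}\label{equal}
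Let $R$ be an unmixed local ring of dimension $d\geq2$ and characteristic
$p>0$. Then conditions {\rm(i)--(iv)} of the Main Theorem are equivalent.
\end{thm}

\begin{proof}
Each condition implies that $R$ is not regular, so $e\geq2$.
Lemma~\ref{hyp} gives (i)$\Rightarrow$(ii). The identity
$\ft_i=\rho_{i-1}+\rho_i$ and Theorem~\ref{main} give
(ii)$\Rightarrow$(iii)$\Rightarrow$(iv).

\medskip

(iv)$\Rightarrow$(i). Let $\rho_i(R)=\eps_d$. Since $\eps_d<1$, the proof of
Theorem~\ref{main}(a) shows that $R$ is generically reduced, hence
reduced. So Lemmas~\ref{arcs} and~\ref{concave} apply. Define $k$-linear
maps
\[L_j\colon\m\to k,\qquad L_j(x)=\phi_j(x)/z \bmod\tau.\]
They describe the tangent directions of the arcs, and $L_j(z)=1$. We are
free to renumber the arcs and to change the splitting field $K$.

\medskip

\emph{Step 1. The $L_j$ are distinct, and we may take $R'=R$.}
If $L_1=L_2$, then $\delta>m$, and Proposition~\ref{key} contradicts
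Lemma~\ref{concave}. So the $L_j$ are distinct. Take for $K$ the smallest
splitting field. Its Galois group over $k((z))$ permutes the $\phi_j$.
This group fixes $z$ and acts trivially on the residue field, so it
preserves each $L_j$. It therefore fixes each $\phi_j$ and is trivial.
Thus we may take $V=k[[z]]$, $\tau=z$ and $m=1$.

Proposition~\ref{key} and Lemmas~\ref{hyp}(b) and~\ref{strict} also show
the following, for any $K$ and any $u\in R'$:
\begin{equation}\label{nondeg}
\text{if $v(\phi_1(u)-\phi_2(u))=m$, then $h_1$ has nondegenerate quadratic
part.}
\end{equation}

\medskip

\emph{Step 2. No three of the $L_j$ are linearly independent.}
Suppose that $L_1,L_2,L_3$ are. Choose $u_2,u_3\in\m$ on which they take
the values $(0,1,0)$ and $(0,0,1)$, respectively. For
$u=\alpha u_2+\beta u_3$, the quadratic part of $h_1$ depends linearly on
$(\alpha,\beta)$. The degenerate forms in $d-1\geq1$ variables are the zeros
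of a homogeneous polynomial of positive degree, namely the discriminant
(the half-discriminant if $p=2$ and $d-1$ is odd). After a finite extension
of $K$, we can therefore make the quadratic part degenerate with
$\alpha,\beta\in V$, one of them a unit. By symmetry let $\alpha$ be a unit.
Then $v(\phi_1(u)-\phi_2(u))=m$, contrary to \eqref{nondeg}.

\medskip

From now on $V=k[[z]]$ and $R'=R$.

\medskip

\emph{Step 3. The multiplicity is two.}
Suppose that $e\geq3$. By Step 2 there is a nontrivial relation
$a_1L_1+a_2L_2+a_3L_3=0$. The $L_j$ are distinct and $L_j(z)=1$, so all $a_j$
are nonzero and $a_1+a_2+a_3=0$. Choose $u\in\m$ with $L_1(u),L_2(u),L_3(u)$
distinct. Form $N$, $C_j$ and $D$ as in the proof of Proposition~\ref{key}.
Let $\Delta$ be the length of the cokernel of
$N\to C_1\oplus C_2\oplus C_3$. We estimate $\Delta$ from both sides.

Let $C_{12}$ be the image of $N$ in $C_1\oplus C_2$, and let $D'$ be the
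cokernel of $N\to C_{12}\oplus C_3$. Then $\Delta=\ell(D)+\ell(D')$. We apply
Lemma~\ref{common} to $D'$, with $Y=Y_1Y_2$ and $Z=Y_3$. On $C_1$ and $C_2$,
the operator $Z^q$ is a scalar of valuation $1$. Since $Y_2$ is injective on
$C_1$, the powers of $Y$ on $C_1$ have the same ranks as those of $Y_1$, and
symmetrically on $C_2$. As before, \eqref{squares} shows that the sum of
the squares of the block sizes of $Y$ on $C_{12}$ over $k((Z))$ is
\[(r-w(h_1,q))+(r-w(h_2,q)).\]
On $C_3$, the operator $Y^q$ is a scalar of valuation $2$. So the
corresponding sum for $Z$ on $C_3$ over $k((Y))$ is $2(r-w(h_3,q))$. Hence
$\ell(D')\leq2(r-w_d(q))$, and with \eqref{D} we get
\begin{equation}\label{upper}
\Delta\leq3r-3w_d(q).
\end{equation}

Put $\rho=\psi_q(q)$. By \eqref{syz}, we can write $N=R^\mu/W$ with
$\mu=r+\rho$ and $W\subset\m R^\mu$. Apply $\phi_j$ and $L_j$ to vectors
coordinatewise. Then $C_j=V^\mu/U_j$, where $U_j$ is the saturation of
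$\phi_j(W)$, a direct summand of rank $\rho$. Its reduction
$\overline U_j\subset k^\mu$ contains $L_j(W)$. The relation among the $L_j$
gives $L_1(W)\subset\overline U_1\cap(\overline U_2+\overline U_3)$. Putting
$\sigma=\dim L_1(W)$, we obtain
\[\dim(\overline U_1+\overline U_2+\overline U_3)\leq3\rho-\sigma.\]
Also $\ell(N/(\p_1,z^2)N)=2\mu-\sigma$, so $\sigma=2\rho-\psi_q(2q)$ by
\eqref{syz}. Now consider the surjection
\[\Theta\colon(V^\mu)^3\to(V/zV)^\mu\oplus(V/z^2V)^\mu,\qquad
(v_1,v_2,v_3)\mapsto\Big(v_1-v_2,\ \sum a_jv_j\Big).\]
It kills the image of $R^\mu$, because $\sum a_j=0$ and $\sum a_jL_j=0$. So
$\Delta\geq3\mu-\ell(U)$, where $U=\Theta(U_1\oplus U_2\oplus U_3)$. The
$V$-module $U$ has at most $3\rho$ generators, and
$zU\cong\overline U_1+\overline U_2+\overline U_3$. Thus
$\ell(U)\leq6\rho-\sigma$, and
\[\Delta\geq3\mu-6\rho+\sigma=3r-\psi_q(q)-\psi_q(2q).\]
Comparison with \eqref{upper} yields $\psi_q(q)+\psi_q(2q)\geq3w_d(q)$.
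Since $\psi_q(q)/q^d$ tends to $\eps_d$, this contradicts
Lemma~\ref{concave} with $s=2$.

\medskip

\emph{Step 4. The ring $R$ is a hypersurface.}
Choose $u\in\m$ with $L_1(u)\neq L_2(u)$. Suppose that $R$ is not a domain.
As $R$ has rank two over the normal ring $A$, the minimal prime
$\fP\subset\p_1$ satisfies $R/\fP=A$. Subtracting an element of $A$ from $u$,
we may assume that $u\in\fP$. Then $h_1=0$, contrary to \eqref{nondeg}. So
$R$ is a domain.

A regular ring of characteristic $p$ is a direct summand of every
module-finite extension \cite{Ho}. Hence $R=A\oplus J\omega$, where $\omega$
lies in the fraction field of $R$ and $J$ is an ideal of $A$ contained in
no prime of height one. The module $A\oplus A\omega$ is the intersection of
the localizations of $R$ at the height one primes of $A$. So it is a
domain, and it is local because $A$ is complete. It lies in $R_c$, since
$R_c$ is normal. Therefore $\phi_1(\omega)$ and $\phi_2(\omega)$ are defined,
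lie in $V$, and agree modulo $z$. Write $u=a+b\omega$ with $a\in A$ and
$b\in J$. Then
\[1=v(\phi_1(u)-\phi_2(u))=v(\phi_1(b))+v(\phi_1(\omega)-\phi_2(\omega)),\]
so $b$ is a unit. Thus $R=A[\omega]$ is a hypersurface of multiplicity two.

By Lemma~\ref{hyp}(c), $\rho_0(R)=\rho_i(R)=\eps_d$. By Lemma~\ref{strict},
$R$ is an ordinary double point.
\end{proof}

\section{An Application to the $F$-signature}

Let $E$ be the injective hull of $k$, and let $a_q(R)$ be the length of the
image of $F^n(k)\to F^n(E)$. The $F$-signature of $R$ is
$s(R)=\lim a_q(R)/q^d$; see \cite{Y,Tu}. The reduction at the start of
Section 2 does not change $a_q(R)$, and after it $a_q(R)$ is the largest
rank of a free summand of $\fn R$. One has $s(Q_d)=1-\eps_d$. Jeffries,
Nakajima, Smirnov, Watanabe and Yoshida conjectured that this is the
largest value for a singular ring \cite[Conjecture 2.10]{JNSWY}.
Castillo-Rey and Mudrak proved this for complete intersections \cite{C-M}.
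The general case follows from \eqref{D}.

\begin{thm}\label{app}
Let $R$ be a local ring of dimension $d\geq1$ and characteristic $p>0$. If
$s(R)>1-\eps_d$, then $R$ is regular.
\end{thm}

\begin{proof}
Suppose that $R$ is not regular. An $F$-finite local ring of positive
$F$-signature is strongly $F$-regular \cite{A-Le}, hence a domain. So
$e\geq2$, and we may use the proof of Proposition~\ref{key} with $i=0$,
$N=\fn R'$ and $r=q^d$.

The ring $R'$ is finite free over $R$ with Gorenstein closed fiber, so
$E'=E\otimes_RR'$ is the injective hull of $k$ over $R'$. The submodules
$E_j=(0:_{E'}\p_j)$ are isomorphic to $K/V$. For $a\geq0$, let $B_a$ be the
image of $(0:_{E_1}\tau^a)\otimes N$ in $E'\otimes N$. Since
$\tau B_{a+1}=B_a$, multiplication by $\tau$ maps $B_{a+2}/B_{a+1}$ onto
$B_{a+1}/B_a$. So $\ell(B_a)$ is a convex function of $a$ vanishing at $0$.
By \eqref{max}, $(0:_{E_1}\tau^m)=k\otimes_RR'$, and flat base change gives
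$\ell(B_m)=m\,a_q(R)$. Hence
\[a_q(R)\leq\ell(B_\delta)/\delta.\]

Let $\xi$ generate the cyclic module $(0:_{E_1}\tau^\delta)=E_1\cap E_2$.
For $j=1,2$, the $V$-module $E_j$ is divisible, so
$E_j\otimes_{R'}N=E_j\otimes_VC_j$. Therefore the surjection
$N\to B_\delta$, $x\mapsto\xi\otimes x$, kills the kernels of both maps
$N\to C_j$, and it factors through $D$. Now \eqref{D} gives
$a_q(R)\leq q^d-w_d(q)$. So $s(R)\leq1-\eps_d$, a contradiction.
\end{proof}

\begin{remark}
We have not determined the rings with $s(R)=1-\eps_d$. In view of
Theorem~\ref{equal}, we expect that for $d\geq2$ they are again the
ordinary double points.
\end{remark}

\begin{thebibliography}{JNSWY}

\bibitem[A-E]{A-E} I. M. Aberbach and F. Enescu, \emph{New estimates of
Hilbert-Kunz multiplicities for local rings of fixed dimension}, Nagoya
Math. J., 212, 2013, 59--85.

\bibitem[A-Le]{A-Le} I. M. Aberbach and G. J. Leuschke, \emph{The
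$F$-signature and strong $F$-regularity}, Math. Res. Lett., 10, 2003, 51--56.

\bibitem[A-Li]{A-Li} I. M. Aberbach and J. Li, \emph{Asymptotic vanishing
conditions which force regularity in local rings of prime characteristic},
Math. Res. Lett., 15, 2008, 815--820.

\bibitem[Av]{Av} L. L. Avramov, \emph{Infinite free resolutions}, in: Six
Lectures on Commutative Algebra, Progr. Math. 166, Birkh\"auser, 1998, 1--118.

\bibitem[C]{C} J. Castillo-Rey, \emph{Strong Watanabe-Yoshida conjecture for
complete intersections}, arXiv:2506.09019.

\bibitem[C-M]{C-M} J. Castillo-Rey and B. Mudrak, \emph{Bounds for
$F$-invariants via essential deformations}, arXiv:2612.21180.

\bibitem[CDHZ]{CDHZ} O. Celikbas, H. Dao, C. Huneke and Y. Zhang,
\emph{Bounds on the Hilbert-Kunz multiplicity}, Nagoya Math. J., 205, 2012,
149--165.

\bibitem[CS-A]{CS-A} N. O. Cox-Steib and I. M. Aberbach, \emph{Bounds for the
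Hilbert-Kunz multiplicity of singular rings}, Acta Math. Vietnam., 49, 2024.

\bibitem[DHN]{DHN} A. De Stefani, C. Huneke and L. N\'u\~nez-Betancourt,
\emph{Frobenius Betti numbers and modules of finite projective dimension},
J. Commut. Algebra, 9, 2017, 455--490.

\bibitem[DPY]{DPY} A. De Stefani, T. Polstra and Y. Yao, \emph{Global
Frobenius Betti numbers and Frobenius Euler characteristics}, Michigan Math.
J., 71, 2022, 533--552.

\bibitem[E-S]{E-S} F. Enescu and K. Shimomoto, \emph{On the upper
semi-continuity of the Hilbert-Kunz multiplicity}, J. Algebra, 285, 2005,
222--237.

\bibitem[H-M]{H-M} C. Han and P. Monsky, \emph{Some surprising Hilbert-Kunz
functions}, Math. Z., 214, 1993, 119--135.

\bibitem[Ho]{Ho} M. Hochster, \emph{Contracted ideals from integral
extensions of regular rings}, Nagoya Math. J., 51, 1973, 25--43.

\bibitem[JNSWY]{JNSWY} J. Jeffries, Y. Nakajima, I. Smirnov, K.-I. Watanabe
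and K. Yoshida, \emph{Lower bounds on Hilbert-Kunz multiplicities and maximal
$F$-signatures}, Math. Proc. Cambridge Philos. Soc., 174, 2023, 247--271.

\bibitem[Ka]{Ka} Y. Kahane, \emph{A proof of a conjecture of
Watanabe--Yoshida via Ehrhart theory}, arXiv:2512.20442.

\bibitem[K]{K} E. Kunz, \emph{Characterizations of regular local rings of
characteristic $p$}, Amer. J. Math., 91, 1969, 772--784.

\bibitem[Li]{Li} J. Li, \emph{Characterizations of regular local rings in
positive characteristics}, Proc. Amer. Math. Soc., 136, 2008, 1553--1558.

\bibitem[Ma]{Mat} H. Matsumura, \emph{Commutative Ring Theory}, Cambridge
Univ. Press, 1986.

\bibitem[Me]{Me} C. Meng, \emph{Hilbert-Kunz multiplicity of quadrics
decreases}, arXiv:2606.04346.

\bibitem[M-M]{M-M} C. Meng and A. Mukhopadhyay, \emph{$h$-function,
Hilbert-Kunz density function and Frobenius-Poincar\'e function},
arXiv:2310.10270.

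\bibitem[Mo]{Mo} P. Monsky, \emph{The Hilbert-Kunz function}, Math. Ann.,
263, 1983, 43--49.

\bibitem[N]{N} M. Nagata, \emph{Local Rings}, Interscience, 1962.

\bibitem[PSSY]{PSSY} I. Pak, B. Shapiro, I. Smirnov and K. Yoshida,
\emph{Hilbert-Kunz multiplicity of quadrics via Ehrhart theory},
arXiv:2508.17915.

\bibitem[Se]{Se} G. Seibert, \emph{Complexes with homology of finite length
and Frobenius functors}, J. Algebra, 125, 1989, 278--287.

\bibitem[S-H]{S-H} I. Swanson and C. Huneke, \emph{Integral Closure of
Ideals, Rings, and Modules}, Cambridge Univ. Press, 2006.

\bibitem[Tr]{Tr} V. Trivedi, \emph{The Hilbert-Kunz density functions of
quadric hypersurfaces}, arXiv:2109.11784.

\bibitem[Tu]{Tu} K. Tucker, \emph{$F$-signature exists}, Invent. Math., 190,
2012, 743--765.

\bibitem[W-Y1]{W-Y1} K.-I. Watanabe and K. Yoshida, \emph{Hilbert-Kunz
multiplicity and an inequality between multiplicity and colength},
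J. Algebra, 230, 2000, 295--317.

\bibitem[W-Y2]{W-Y2} K.-I. Watanabe and K. Yoshida, \emph{Hilbert-Kunz
multiplicity of three-dimensional local rings}, Nagoya Math. J., 177, 2005,
47--75.

\bibitem[Y]{Y} Y. Yao, \emph{Observations on the $F$-signature of local rings
of characteristic $p$}, J. Algebra, 299, 2006, 198--218.

\end{thebibliography}

\end{document}
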